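\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amsfonts}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\eps}{\epsilon}
\newcommand{\tM}{\widetilde M}
\newcommand{\tE}{\widetilde E}

\begin{document}
\title{A sharp collapsing theorem for scalar curvature\\ in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

This paper extends the theorem on locally collapsed $3$-manifolds that was stated by Perelman \cite[Theorem 7.4]{P} and proved, among others, by Morgan and Tian \cite{MT}. We replace its lower bound on sectional curvature by an integral bound on scalar curvature, and we determine the best constant in that bound. Write $R$ for the scalar curvature and $R_-=\max(-R,0)$. Let $v_0=0.9427\ldots$ be the volume of the Weeks manifold, the smallest orientable hyperbolic $3$-manifold.

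\begin{thm}\label{A}
There is a universal constant $\Lambda$ with the following property. Let $M$ be a closed, orientable Riemannian $3$-manifold. Suppose that for each $x\in M$ there is a radius $\rho=\rho(x)>0$ such that
\begin{equation}\label{hyp}
\int_{B(x,\rho)}\Bigl(\frac{R_-}{6}+\frac{\Lambda^2}{\rho^2}\Bigr)^{3/2}d\vol<v_0 .
\end{equation}
Then $M$ is a graph manifold.
\end{thm}

As in \cite{MT}, graph manifolds are allowed to be connected sums. Condition (\ref{hyp}) is scale invariant, and no relation is assumed between the radii at different points. By Minkowski's inequality, for every $v<v_0$ there is $w>0$ such that (\ref{hyp}) follows from
$$\int_{B(x,\rho)}(R_-/6)^{3/2}\le v\qquad\text{and}\qquad \vol B(x,\rho)\le w\rho^3 .$$

The constant $v_0$ cannot be increased, whatever $\Lambda$ is: on the Weeks manifold the integral in (\ref{hyp}) tends to $v_0$ as $\rho\to\infty$. Conversely, a closed graph manifold has metrics of bounded curvature and arbitrarily small volume \cite{ChG,Soma}, and these satisfy (\ref{hyp}) with $\rho=1$. So the existence of a metric satisfying (\ref{hyp}) characterizes closed graph manifolds.

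Our second theorem concerns manifolds that are only partly collapsed. Let $V(M)$ be the total volume of the hyperbolic pieces in the geometric decomposition of $M$.

\begin{thm}\label{B}
Let $M$ be a closed, orientable Riemannian $3$-manifold and let $r>0$. Let $M_+(r)$ be the set of points at which (\ref{hyp}) fails for $\rho=r$. Then
$$V(M)\le\int_{M_+(r)}\Bigl(\frac{R_-}{6}+\frac{\Lambda^2}{r^2}\Bigr)^{3/2}d\vol .$$
\end{thm}

Thus only the thick part contributes to the hyperbolic volume. Letting $r\to\infty$ recovers Perelman's inequality $V(M)\le\int_M(R_-/6)^{3/2}$. Hyperbolic manifolds show that the right side cannot be multiplied by any constant less than $1$.

For manifolds with boundary we obtain the following. We denote the double of $M$ by $DM$.

\begin{cor}\label{C}
Let $M$ be a compact, orientable Riemannian $3$-manifold whose boundary, if any, has non-negative mean curvature. Suppose that each point satisfies (\ref{hyp}) with $v_0/2$ in place of $v_0$. This is the case if each point is the center of a ball $B(x,\rho)$ with
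$$R\ge-6\rho^{-2}\ \text{ on }B(x,\rho),\qquad \vol B(x,\rho)<\tfrac12v_0(1+\Lambda^2)^{-3/2}\rho^3 .$$
Then $DM$ is a graph manifold. If $\partial M$ consists of tori, then $M$ is a graph manifold.
\end{cor}

The collapsing theorem of \cite{MT} reaches the last conclusion from a lower bound on the sectional curvature of these balls, bounds on the derivatives of curvature, and a convex incompressible boundary with small components and almost hyperbolic collars. It is therefore a special case of Corollary~\ref{C}.

Under two-sided curvature bounds, collapsed $3$-manifolds are described by the theory of Cheeger and Gromov. The case of a lower bound on sectional curvature is treated by Shioya and Yamaguchi \cite{SY}, Morgan and Tian \cite{MT}, Bessi\`eres, Besson, Boileau, Maillot and Porti \cite{B5}, Cao and Ge \cite{CaoGe}, and Kleiner and Lott \cite{KL2}. It is known that the derivative bounds can be dropped there \cite{SY,KL2}. The use of simplicial volume in this problem appears in \cite{B5}. For Ricci curvature, Gromov's isolation theorem \cite{G1} says that a closed manifold with ${\rm Ric}\ge-2$ and with all unit balls of small volume has zero simplicial volume; in dimension three it is then a graph manifold.

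All of these arguments depend on comparison geometry, which scalar curvature does not provide. For instance, the bound $R\ge-6$ gives no control of volume entropy \cite{KSX}. The earlier results for scalar curvature that we know of are global. Perelman's inequality (see \cite{KL1,AST}) shows that $M$ is a graph manifold if the integral of $(R_-/6)^{3/2}$ over \emph{all} of $M$ is less than $v_0$. The recent preprints \cite{MWXYZ,OAI}, which we do not use, relate scalar curvature to simplicial volume in all dimensions, also globally. In Theorem~\ref{A} the total integral may be arbitrarily large. To our knowledge the theorem is new even when $R\ge-6$ and all unit balls have small volume.

We use the Geometrization Theorem and Perelman's inequality, so we do not obtain a new proof of either. We have not tried to optimize $\Lambda$, or the constant $v_0/2$ in Corollary~\ref{C}.

\section{Scalar collapsing: preliminary remarks}

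Manifolds are oriented. Except in the proof of Corollary~\ref{C}, $M$ is a closed, connected Riemannian $3$-manifold. A \emph{domain} is a compact smooth submanifold of codimension $0$, possibly empty or disconnected. It is \emph{toral} if each boundary component is a sphere or a torus; the tori may be compressible. For a domain $E$ we write $E'$ for the closure of its complement. Mean curvature $H$ is the sum of the principal curvatures, positive on the boundary of a round ball, and $H_-=\max(-H,0)$. We put $N_t(K)=\{x: d(x,K)<t\}$ and
$$d\mu_\eps=(R_-/6+\eps^{-2})^{3/2}\,d\vol .$$
The measure $\mu_\eps$ decreases as $\eps$ increases. Also $\mu_{\eps/2}\le8\mu_\eps$ and $\vol\le\eps^3\mu_\eps$. Condition (\ref{hyp}) reads $\mu_{\rho/\Lambda}(B(x,\rho))<v_0$.

\subsection{Results on hyperbolic volume}

For a compact $3$-manifold $\Omega$ put $V(\Omega)=\frac12V(D\Omega)$. This agrees with the previous definition when $\Omega$ is closed. We quote three facts.
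\begin{enumerate}
\item[(V1)] For closed $P$ we have $V(P)=v_3\|P\|$, where $\|P\|$ is the simplicial volume and $v_3$ is the volume of the regular ideal tetrahedron. Moreover $V(P)=0$ exactly when every component of $P$ is a graph manifold \cite{G1,Soma,P}.
\item[(V2)] If $\Omega$ has a metric with $R\ge-6$ and $H\ge0$, then $V(\Omega)\le\vol\Omega$. For closed manifolds this is due to Perelman \cite[\S3]{AST}. The general case follows since the doubled metric is a uniform limit of smooth metrics with $R\ge-6$ \cite[\S4]{AST}.
\item[(V3)] An orientable hyperbolic $3$-manifold has volume at least $v_0$ if it is closed \cite{GMM}, at least $2.02$ if it has a cusp \cite{CM}, and at least $6.45$ if it is compact with non-empty geodesic boundary \cite{KM}.
\end{enumerate}

\begin{lem}\label{gap}
If $V(\Omega)<v_0$, then $V(\Omega)=0$.
\end{lem}

\begin{proof}
We may take $\Omega$ connected with non-empty boundary. Decomposing $\Omega$ along spheres and compressing disks writes $D\Omega$ as a connected sum. The summands are copies of $S^2\times S^1$, closed manifolds occurring in pairs, and doubles $D\Omega_i$ of irreducible manifolds with incompressible boundary. Suppose $0<V(D\Omega)<2v_0$. Since $2v_0<2.02$, there is exactly one hyperbolic piece and it is closed. It must be some $D\Omega_i$. Then $\Omega_i$ is atoroidal and acylindrical, so by Thurston's theorem it is hyperbolic with geodesic boundary. By (V3), $V(\Omega)\ge6.45$, a contradiction.
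\end{proof}

\subsection{Plan of the argument}

Soap bubbles take the place of local models. They give two ways of enclosing a compact set in a domain.

\begin{prop}\label{enclose}
There are universal constants $a\ge3$ and $\tau>0$ such that the following hold for every compact $K\subset M$ and every $\eps>0$.
\begin{enumerate}
\item There is a domain $\Omega\subset N_{3\eps}(K)$ with $K\subset\inte\Omega$ and $V(\Omega)\le\mu_\eps(\Omega)$.
\item Let $S\supset N_{a\eps}(K)$ be an open set. Suppose that for each $x\in S$ there is $s>0$ with
$$\mu_\eps(S\cap B(x,s))\le1,\qquad \vol(S\cap B(x,s))\le\tau s^3 .$$
Then there is a toral domain $E\subset N_{a\eps}(K)$ with $K\subset\inte E$.
\end{enumerate}
\end{prop}

\begin{defn}
A toral domain is \emph{trivial} if each of its components lies in the interior of a domain $\Omega$ with $V(\Omega)=0$. A toral domain $W$ is \emph{removable} if there are toral domains $W=W_0,W_1,\dots,W_n$ and trivial toral domains $G_0,\dots,G_{n-1}$ such that $W_n$ is trivial and
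$$W_k\subset\inte G_k\cup\inte W_{k+1}\qquad(0\le k<n).$$
\end{defn}

By Lemma~\ref{gap} and Part 1 of the proposition, a toral domain $E$ is trivial whenever, for some $\eps$,
\begin{equation}\label{triv}
\mu_\eps(N_{3\eps}(E))<v_0 .
\end{equation}

The idea is to remove trivial domains from $M$ in rounds, halving the scale $\eps$ in each round. We choose the removed domains so that the $\mu_\eps$-measure of what remains decays geometrically. Once the remainder satisfies (\ref{triv}) we stop.

\subsection{The decomposition theorem}

Put $\Lambda_0=\max(2048a,\,4\tau^{-1/3})$ and $\Lambda=2\Lambda_0$.

\begin{thm}\label{decomp}
Let $W\subset M$ be a toral domain and let $\eps_0>0$. Suppose that each point $x$ in the closure of $N_{2a\eps_0}(W)$ has a radius $0<\rho(x)<\Lambda_0\eps_0$ with
$$\mu_{\rho(x)/\Lambda_0}(B(x,\rho(x)))<v_0 .$$
Then $W$ is removable.
\end{thm}

The boundaries of the domains in such a chain may cross one another, so the usual additivity of simplicial volume does not apply. We use the following substitute.

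\begin{prop}\label{top}
If $W$ is removable and $\Omega$ is a domain with $W'\subset\inte\Omega$, then $V(M)\le V(\Omega)$.
\end{prop}

Proposition~\ref{top} is proved in Section~\ref{cocycles}, Proposition~\ref{enclose} in Sections~\ref{bubbles}--\ref{toral}, and Theorem~\ref{decomp} in Section~\ref{global}.

\subsection{Deduction of the main results}

\begin{proof}[Proof of Theorem~\ref{A}]
If some $\rho(x)$ exceeds the diameter of $M$, we can use that radius at every point. So we may assume that the radii are bounded. Theorem~\ref{decomp}, with $\eps_0$ large, shows that $M$ is removable. Proposition~\ref{top} with $\Omega=\emptyset$ gives $V(M)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Put $\eps=r/\Lambda$, so that $r/2=\Lambda_0\eps$. Let $M_-=M\setminus M_+(r)$ and $S=N_{r/2}(M_-)$. For $x\in S$ we have $\mu_\eps(B(x,r/2))<v_0$, and hence $\vol B(x,r/2)\le\eps^3\le\tau(r/2)^3$. Apply Part 2 of Proposition~\ref{enclose} to the closure of $N_{3\eps}(M_-)$, and call the resulting toral domain $W$. The closure of $N_{4a\eps}(W)$ lies in $S$. So $W$ is removable, by Theorem~\ref{decomp} with $\eps_0=2\eps$ and $\rho\equiv r/2$. Since $N_{3\eps}(W')\subset M_+(r)$, Part 1 of Proposition~\ref{enclose} encloses $W'$ in a domain $\Omega$ with $V(\Omega)\le\mu_\eps(M_+(r))$. Now apply Proposition~\ref{top}.
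\end{proof}

\begin{proof}[Proof of Corollary~\ref{C}]
A ball in $DM$ folds into the corresponding ball of $M$. So every point of $DM$ satisfies (\ref{hyp}), the integral being taken off the seam. Since $H\ge0$, the doubled metric is the uniform limit of smooth metrics $g_\delta$ that agree with it outside a $\delta$-collar of the seam and whose scalar curvature is bounded below independently of $\delta$ \cite[Proposition 3.1]{Miao}. The inequality (\ref{hyp}) is strict. After a slight decrease of $\rho$ it therefore persists for nearby centers and for $g_\delta$ with $\delta$ small. By compactness a single $g_\delta$ satisfies the hypothesis of Theorem~\ref{A}, so $V(DM)=0$.

If $\partial M$ consists of tori, each prime summand of $M$ is closed, is a solid torus, or has incompressible boundary. A hyperbolic piece of any summand would be a hyperbolic piece of $DM$. So there is none, and $M$ is a graph manifold.
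\end{proof}

\section{Bounded cocycles and toral domains}\label{cocycles}

By a \emph{cocycle} we mean a bounded, alternating, $\pi_1(M)$-invariant function $c\colon\tM^4\to\mathbb R$ that satisfies $\sum_i(-1)^ic(x_0,\dots,\hat x_i,\dots,x_4)=0$. Here $\tM$ is the universal cover. Evaluating $c$ on the vertices of lifts of the oriented $3$-simplices of a triangulation gives a number $\langle c,M\rangle$, independent of the triangulation. Gromov's duality \cite{G1} (see also \cite[\S2]{BBF}) says that
\begin{equation}\label{dual}
\|M\|=\sup\{\langle c,M\rangle:\|c\|_\infty\le1\}.
\end{equation}
We say that $c$ \emph{vanishes along} $A\subset M$ if $c(x_0,\dots,x_3)=0$ whenever two of the $x_i$ are joined by a path in the preimage of $A$.

\subsection{Localizing a cocycle}

The following construction is a version of the one used by Bucher, Burger, Frigerio, Iozzi, Pagliantini and Pozzetti \cite{BBF}, following Gromov, for graphs of groups.

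Let $E$ be a toral domain, and let $\mathcal T$ be the set of components of the preimage of $\partial E$ in $\tM$. Choose a base point on each component of $\partial E$, and a basis of the fundamental group of each torus. For $T\in\mathcal T$ choose $t\in T$ over the base point. If $T$ covers a torus, let $m^n_T$ be the average of the point masses at the images of $t$ under the monodromy of the elements of $[-n,n]^2\cap\mathbb Z^2$. If $T$ is a sphere, let $m_T^n$ be the point mass at $t$. Another choice of $t$ changes $m^n_T$ by $O(1/n)$ in total variation.

Extend a cocycle $c$ to $(\tM\sqcup\mathcal T)^4$ by integrating against $m^n_T$ in each argument equal to some $T\in\mathcal T$, with the same $n$ in all arguments, and taking the limit along a fixed non-principal ultrafilter. The extension is alternating and invariant, satisfies the cocycle identity, and has the same norm.

Let $\tE$ be a component of the preimage of $E$. Each of its boundary components separates $\tM$. Define $p_{\tE}(x)=x$ for $x\in\inte\tE$. For any other $x$, let $p_{\tE}(x)\in\mathcal T$ be the boundary component of $\tE$ that contains $x$ or separates it from $\inte\tE$. Put
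$$c_E(x_0,\dots,x_3)=\sum_{\tE}c\bigl(p_{\tE}(x_0),\dots,p_{\tE}(x_3)\bigr).$$
At most one term is non-zero. Indeed, given $\tE_1\ne\tE_2$, every $x$ satisfies $p_{\tE_1}(x)=p_{\tE_1}(\tE_2)$ or $p_{\tE_2}(x)=p_{\tE_2}(\tE_1)$. Two of the four points satisfy the same one of these equations, and the corresponding term vanishes. Thus $c_E$ is a cocycle with $\|c_E\|_\infty\le\|c\|_\infty$. It is additive over disjoint unions of domains.

\begin{lem}\label{local}
Let $E$ be a toral domain and $c$ a cocycle.
\begin{enumerate}
\item $\langle c,M\rangle=\langle c_E,M\rangle+\langle c_{E'},M\rangle$.
\item $c_E$ vanishes along $E'$. If $c$ vanishes along $A$, then $c_E$ vanishes along $A\cap\inte E$.
\item If $E\subset\inte\Omega$ for a domain $\Omega$, then $v_3|\langle c_E,M\rangle|\le\|c\|_\infty V(\Omega)$.
\end{enumerate}
\end{lem}

\begin{proof}
Triangulate $M$ with $E$ as a subcomplex. Let $q$ send each vertex of $\tM$ lying on some $T\in\mathcal T$ to $T$, and every other vertex to itself. The map $p_{\tE}$ is constant on each $3$-simplex not contained in $\tE$. Hence
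\begin{equation}\label{sum}
\langle c_E,M\rangle=\sum_{\sigma\subset E}c(q\tilde\sigma),
\end{equation}
where $\tilde\sigma$ is a lift of $\sigma$. The prism operator is an equivariant chain homotopy from $q$ to the inclusion, so $\sum_{\sigma\subset M}c(q\tilde\sigma)=\langle c,M\rangle$. This proves Part 1.

Every $p_{\tE}$ is constant on each component of the preimage of $E'$, which gives the first assertion of Part 2. Now let $x_0,x_1$ be joined by a path over $A\cap\inte E$, lying in $\tE_0$ say. For $\tE\ne\tE_0$ they have the same projection. The term for $\tE_0$ is a limit of averages of values $c(x_0,x_1,\cdot,\cdot)$, all of which are zero.

For Part 3 we may assume that $\Omega$ is connected. If $\Omega=M$, apply (\ref{dual}) to $\pm c_E$. Otherwise the double $Q=D\Omega$ is connected and contains disjoint copies $E^+$ and $E^-$ of $E$. The folding map $Q\to\Omega\subset M$ preserves orientation on $E^+$ and reverses it on $E^-$. Let $\hat c$ be the pull-back of $c$ to $Q$, and use the same base points and bases on $\partial E^\pm$ as on $\partial E$. The lifted folding map carries the measures $m^n_T$ for $E^\pm$ to those for $E$, up to $O(1/n)$. So (\ref{sum}) gives $\langle\hat c_{E^\pm},Q\rangle=\pm\langle c_E,M\rangle$. Since $E^+\cup E^-$ is a toral domain, at most one term in $\hat c_{E^+}-\hat c_{E^-}$ is non-zero, and this cocycle has norm at most $\|c\|_\infty$. Therefore $2|\langle c_E,M\rangle|\le\|c\|_\infty\|Q\|$.
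\end{proof}

\subsection{Unions of null domains}

Call a toral domain $E$ \emph{null} if $\langle c_E,M\rangle=0$ for every cocycle $c$ and all the choices above. This property is invariant under isotopy. Trivial domains are null, by Part 3 of Lemma~\ref{local}.

\begin{lem}\label{union}
Let $W,E_1,E_2$ be toral domains with $W\subset\inte E_1\cup\inte E_2$. If $E_1$ and $E_2$ are null, so is $W$.
\end{lem}

\begin{proof}
After a small isotopy, $\partial E_1$ and $\partial E_2$ are transverse. Given $c$, put
$$c_1=c_W,\qquad c_2=(c_1)_{E_1'},\qquad c_3=(c_2)_{E_2'} .$$
By Part 1 of Lemma~\ref{local} and the hypothesis, $\langle c_1,M\rangle=\langle c_2,M\rangle=\langle c_3,M\rangle$. By Part 2, $c_3$ vanishes along each of the three sets
$$E_2,\qquad E_1\setminus E_2,\qquad M\setminus(E_1\cup E_2).$$
Triangulate $M$ so that $E_1$ and $E_2$ are full subcomplexes. Each $3$-simplex has two vertices in the same one of these sets, and the edge joining them lies in that set too. So $c_3$ vanishes on every $3$-simplex, and $\langle c_W,M\rangle=0$.
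\end{proof}

\begin{proof}[Proof of Proposition~\ref{top}]
By Lemma~\ref{union} and downward induction on $k$, a removable domain $W$ is null. For $\|c\|_\infty\le1$, Lemma~\ref{local} then gives
$v_3\langle c,M\rangle=v_3\langle c_{W'},M\rangle\le V(\Omega)$. Apply (\ref{dual}) and (V1).
\end{proof}

\section{Soap bubbles}\label{bubbles}

\subsection{Three inequalities}

We use Gromov's $\mu$-bubbles \cite{G2}. Part 3 of the next lemma is the usual form of the stability argument of Schoen and Yau \cite{SchY}. We write $\kappa$ for Gauss curvature.

\begin{lem}\label{bubble}
Let $X$ be a compact Riemannian $3$-manifold and let $\lambda>0$. Let $\varphi\colon X\to[-\pi/2,\pi/2]$ be smooth, with $\partial X=\varphi^{-1}(\pm\pi/2)$, with $d\varphi\neq0$ on $\partial X$, and with $|\nabla\varphi|\le\lambda/2$. Then there is a domain $X_-\subset X$ that contains a neighborhood of $\varphi^{-1}(-\pi/2)$, misses $\varphi^{-1}(\pi/2)$, and whose frontier is a smooth closed surface $\Sigma$ with the following properties. For all Lipschitz functions $u$, $\zeta\ge0$ and $\psi$:
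\begin{enumerate}
\item $2\int_\Sigma H_-u^2\le\int_{X_-}(4|\nabla u|^2+\lambda^2u^2)$;
\item $\int_\Sigma\zeta\le\int_X(|\nabla\zeta|+2\lambda\zeta)$;
\item $\int_\Sigma(|\nabla\psi|^2+\kappa\psi^2)\ge\frac12\int_\Sigma(R-\lambda^2)\psi^2$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $h=\lambda\tan\varphi$, so that $2|\nabla h|\le\lambda^2+h^2$. Among sets of finite perimeter that agree with $\{\varphi<0\}$ near $\partial X$, minimize
$$\area(\Sigma)+\int_X\bigl(1_{X_-}-1_{\{\varphi<0\}}\bigr)h .$$
Near $\partial X$ the function $|h|$ exceeds the mean curvature of the level sets of $\varphi$, so these are barriers. A minimizer therefore exists and has smooth, possibly empty, frontier; see \cite[Proposition 2.1]{Zhu} or \cite{CL}. It satisfies $H=-h$.

Let $f\ge0$ be Lipschitz on $X_-$ and vanish near $\partial X$. Comparing $X_-$ with $X_-\setminus\{f>t\}$ gives, for almost every $t>0$,
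$$\area(\Sigma\cap\{f>t\})+\int_{\{f>t\}}h\le\area\{f=t\}.$$
Integrating in $t$, we obtain
\begin{equation}\label{trace}
\int_\Sigma f\le\int_{X_-}(|\nabla f|-hf).
\end{equation}
For Part 1 take $f=2\max(h,0)u^2$. Where $h>0$ the integrand on the right is at most
$$(\lambda^2+h^2)u^2+4h|u||\nabla u|-2h^2u^2\le\lambda^2u^2+4|\nabla u|^2 .$$

For Part 2 take $f=\zeta\,\beta(\varphi)$, where $\beta$ rises linearly from $0$ at $-\pi/4$ to $1$ at $0$ and is constant elsewhere. On the support of $f$ we have $-h\le\lambda$ and $|\nabla\beta(\varphi)|\le\lambda$. Thus $\int_{\Sigma\cap\{\varphi\ge0\}}\zeta\le\int_{X_-}(|\nabla\zeta|+2\lambda\zeta)$. The complement of $X_-$ is a minimizer for $-\varphi$, and the same argument there handles $\Sigma\cap\{\varphi\le0\}$.

Finally, let $A$ be the second fundamental form and $\nu$ the outward normal. Stability says that $\int_\Sigma|\nabla\psi|^2\ge\int_\Sigma({\rm Ric}(\nu,\nu)+|A|^2-\partial_\nu h)\psi^2$. By the Gauss equation,
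$${\rm Ric}(\nu,\nu)+|A|^2=\tfrac12(R+H^2+|A|^2)-\kappa\ge\tfrac12(R+h^2)-\kappa .$$
Together with $2|\nabla h|\le\lambda^2+h^2$ this proves Part 3.
\end{proof}

We shall apply the lemma in a \emph{band of scale $\ell$} around a compact set $K\ne\emptyset$. This is a set $X=\{|\varphi|\le\pi/2\}$, where $\varphi$ is smooth on $M$, the numbers $\pm\pi/2$ are regular values, $|\nabla\varphi|\le1/(2\ell)$, and
$$\varphi<-\pi/2\ \text{ on }K,\qquad\varphi>\pi/2\ \text{ outside }N_{7\ell}(K).$$
To obtain $\varphi$, smooth the function $0.49\,d(K,\cdot)/\ell-1.65$ and add a small generic constant. The lemma then yields a domain $\{\varphi\le-\pi/2\}\cup X_-$ with boundary $\Sigma$. This domain lies in $N_{7\ell}(K)$ and has $K$ in its interior.

\subsection{A local form of Perelman's inequality}

\begin{proof}[Proof of Part 1 of Proposition~\ref{enclose}]
Take $\lambda=\sqrt6/\eps$ and a band of scale $1/\lambda$, and let $\Omega$ be the resulting domain. It lies in $N_{3\eps}(K)$, since $7/\sqrt6<3$. Fix $\delta>0$. Choose smooth positive functions $f$ on $\Omega$ and $b$ on $\partial\Omega$ with $R_-\le f\le R_-+\delta$ and $b\ge H_-$. If $b$ is close enough to $H_-$, then Part 1 of Lemma~\ref{bubble} and the Sobolev trace inequality give
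\begin{equation}\label{trace2}
2\int_{\partial\Omega}bu^2\le\int_\Omega\bigl(8|\nabla u|^2+(\lambda^2+\delta)u^2\bigr)\quad\text{for all }u .
\end{equation}
Consider the problem
$$-8\Delta u-fu+6u^5=0\ \text{ in }\Omega,\qquad4\partial_\nu u=bu\ \text{ on }\partial\Omega .$$
A small positive constant is a subsolution. If $u_0>0$ satisfies $4\partial_\nu u_0\ge bu_0$, then a large multiple of $u_0$ is a supersolution. So there is a smooth positive solution $u$. The metric $u^4g$ has scalar curvature $u^{-5}(-8\Delta u+Ru)\ge-6$, and its boundary has mean curvature $u^{-3}(4\partial_\nu u+Hu)\ge0$. By (V2), $V(\Omega)\le\int_\Omega u^6$.

Multiplying the equation by $u$ and using (\ref{trace2}), we find $6\int u^6\le\int(R_-+\lambda^2+2\delta)u^2$. By H\"older's inequality,
$$\int_\Omega u^6\le\int_\Omega\bigl(R_-/6+\eps^{-2}+\delta/3\bigr)^{3/2}.$$
Let $\delta\to0$.
\end{proof}

\section{Collapsed stable surfaces}\label{surfaces}

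To control the genus of a bubble we need a collapsing theorem in dimension two. Its proof combines Pogorelov's test function method, as presented in \cite{BC}, with Papasoglu's minimal separating sets \cite{Pap}. The use of the latter with variable radii is due to Nabutovsky \cite{N}.

\begin{lem}\label{2D}
There is $\tau_0>0$ with the following property. Let $\Sigma$ be a closed, connected, orientable Riemannian surface, and let $f\ge0$ be a continuous function such that
\begin{equation}\label{stab}
\int_\Sigma\bigl(3|\nabla\psi|^2+(\kappa+f)\psi^2\bigr)\ge0
\end{equation}
for all Lipschitz $\psi$. Suppose that each $x\in\Sigma$ has a radius $s=s(x)>0$ with $\area B(x,s)\le\tau_0s^2$ and $\int_{B(x,s)}f\le\tau_0$. Then $\Sigma$ is a sphere or a torus.
\end{lem}

\begin{proof}
If the closure of one of these balls is all of $\Sigma$, then $\psi=1$ gives $2\pi\chi(\Sigma)\ge-\tau_0$, and we are done. So assume that this does not happen.

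{\bf Step 1: $\pi_1(B(x,s/2))$ has cyclic image in $\pi_1(\Sigma)$.}
Write $B_t=B(x,t)$, and let $L(t)$ be the length of its boundary. The inequality of Fiala, Hartman and Shiohama--Tanaka states that
$$L'(t)\le2\pi\chi(B_t)-\int_{B_t}\kappa$$
in the sense of distributions \cite[\S2.1]{BC}. It is stated there for complete non-compact surfaces, and it applies on $(0,s)$ because we can open a cusp outside the closure of $B_s$.

Take $\psi=\xi(d(x,\cdot)/s)$, where $\xi$ is a fixed smooth non-increasing function equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Put $\theta(t)=-\frac{d}{dt}\xi^2(t/s)$. Then $\theta\ge0$, $\int\theta=1$ and $|\theta'|\le Cs^{-2}$, with $C$ universal. We have
$$\int_\Sigma\kappa\psi^2=\int\theta(t)\Bigl(\int_{B_t}\kappa\Bigr)dt\le2\pi\int\theta(t)\chi(B_t)\,dt+\int\theta'L\,dt .$$
Since $\int_0^sL=\area B_s$, inequality (\ref{stab}) gives $2\pi\int\theta(t)\chi(B_t)\,dt\ge-C\tau_0$. If $\tau_0$ is small, then $\chi(B_t)\ge0$ for some $t\in(s/2,s)$. That ball is a disk or an annulus, which proves Step 1.

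{\bf Step 2: a covering of multiplicity two.}
Cover $\Sigma$ by finitely many balls $B(x_i,s_i/8)$, where $s_i=s(x_i)$, and put $D_i=B(x_i,s_i/2)$. By the coarea formula there is $t_i\in(s_i/4,s_i/2)$ such that the circle $C_i=\{d(x_i,\cdot)=t_i\}$ has length at most $4\tau_0s_i$. Here length means $1$-dimensional Hausdorff measure.

Call a compact set $Z$ \emph{separating} if each component of its complement lies in some $D_i$. The union of the $C_i$ is separating. Choose a separating $Z$ whose length is within $\tau_0\min_is_i$ of the infimum. The set $(Z\setminus B(x_i,t_i))\cup C_i$ is also separating, so $Z\cap B(x_i,t_i)$ has length at most $5\tau_0s_i$. For $\tau_0<1/40$ it follows that $Z$ misses some circle about $x_i$ with radius between $s_i/8$ and $s_i/4$. The parts of $Z$ inside these circles are open and closed in $Z$, and they cover it. Hence $Z$ is a finite disjoint union of compact sets, each contained in some $D_i$.

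Thicken these compact sets to disjoint open subsets of the $D_i$. The components of the thickened sets and of $\Sigma\setminus Z$ form an open covering of multiplicity at most $2$. By Step 1, the fundamental group of each member has cyclic image in $\pi_1(\Sigma)$. Gromov's vanishing theorem \cite[\S3.1]{G1} says that a closed $n$-manifold has zero simplicial volume if it has an open covering of multiplicity at most $n$ whose members have amenable image in the fundamental group. Thus $\Sigma$ has genus at most one.
\end{proof}

\section{Toral domains in dimension three}\label{toral}

We now prove Part 2 of Proposition~\ref{enclose}. Let $\lambda,\tau\in(0,1]$ be constants to be fixed below, and put $a=7/\lambda$. Let $X\subset S$ be a band of scale $\eps/\lambda$ around $K$. Throughout this section $C$ denotes universal constants.

\subsection{A conformal change}

The hypothesis bounds $R_-$ only in an integral sense. We first convert it into a pointwise bound. Choose a smooth function $F$ on $X$ lying between $R_-/6+\eps^{-2}$ and twice that quantity, and solve
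\begin{equation}\label{omega}
4\Delta\omega+3|\nabla\omega|^2=6e^{2\omega}-6F\ \text{ in }X,\qquad\partial_\nu\omega=0\ \text{ on }\partial X .
\end{equation}
For $u=e^{3\omega/4}$ the equation is $\frac{16}3\Delta u=6u^{11/3}-6Fu$. The constants with $e^{2\omega}=\eps^{-2}$ and $e^{2\omega}=\max F$ are a subsolution and a supersolution. So there is a smooth solution with $e^{\omega}\ge\eps^{-1}$. The metric $\hat g=e^{2\omega}g$ satisfies $|\nabla\varphi|_{\hat g}\le\lambda/2$, and its scalar curvature $\hat R$ satisfies
\begin{equation}\label{Rhat}
e^{2\omega}\hat R=R-4\Delta\omega-2|\nabla\omega|^2\ge|\nabla\omega|^2-6e^{2\omega}.
\end{equation}

Apply Lemma~\ref{bubble} to $(X,\hat g)$. We obtain a domain $E\subset N_{a\eps}(K)$, with $K$ in its interior and with boundary $\Sigma$. It remains to show that each component of $\Sigma$ satisfies the hypotheses of Lemma~\ref{2D}. From here on all quantities refer to the original metric $g$.

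The Dirichlet integral on $\Sigma$ is conformally invariant, and the curvature form of $\hat g|_\Sigma$ is $(\kappa-\Delta_\Sigma\omega)\,dA$. So Part 3 of Lemma~\ref{bubble} and (\ref{Rhat}) give
$$\int_\Sigma\bigl(|\nabla\psi|^2+(\kappa-\Delta_\Sigma\omega)\psi^2\bigr)\ge\frac12\int_\Sigma\bigl(|\nabla\omega|^2-7e^{2\omega}\bigr)\psi^2 .$$
Integration by parts shows that $-\int_\Sigma\psi^2\Delta_\Sigma\omega\le\int_\Sigma(2|\nabla\psi|^2+\frac12|\nabla\omega|^2\psi^2)$. Hence (\ref{stab}) holds on each component of $\Sigma$ with $f=4e^{2\omega}$.

\subsection{Local estimates}

Let $\eta$ be a Lipschitz function with $0\le\eta\le1$. Multiply (\ref{omega}) by $\eta^6e^\omega$ and integrate over $X$. The left side becomes
$$-\int e^\omega\bigl(\eta^6|\nabla\omega|^2+24\eta^5\nabla\eta\cdot\nabla\omega\bigr)\le144\int\eta^4e^\omega|\nabla\eta|^2 .$$
Thus $\int\eta^6e^{3\omega}\le\int\eta^4e^\omega(F+24|\nabla\eta|^2)$, and H\"older's inequality gives
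\begin{equation}\label{est1}
\int_X\eta^6e^{3\omega}\le\int_{X\cap\{\eta>0\}}(F+24|\nabla\eta|^2)^{3/2}.
\end{equation}
Multiplying (\ref{omega}) by $\eta^2$ instead, and dropping $F$, we get
\begin{equation}\label{est2}
\int_X\eta^2|\nabla\omega|^2\le\int_X(8|\nabla\eta|^2+3\eta^2e^{2\omega}).
\end{equation}

Fix $x\in\Sigma$ and let $s$ be the radius provided by the hypothesis. Put $B_j=X\cap B(x,js/4)$ for $1\le j\le4$. Then $\vol B_4\le\tau s^3$ and $\int_{B_4}F^{3/2}\le C$. For $j\le3$ let $\eta_j$ be a cut-off function equal to $1$ on $B_j$ and to $0$ outside $B_{j+1}$, with $|\nabla\eta_j|\le4/s$. Using $\eta_3$ in (\ref{est1}), and then H\"older's inequality, we find
$$\int_{B_3}e^{3\omega}\le C,\qquad\int_{B_3}e^{2\omega}\le C\tau^{1/3}s,\qquad\int_{B_3}e^{\omega}\le C\tau^{2/3}s^2 .$$
Using $\eta_2$ in (\ref{est2}) we find $\int_{B_2}|\nabla\omega|^2\le Cs$, and therefore $\int_{B_2}|\nabla\omega|\le C\tau^{1/2}s^2$.

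In terms of $g$, Part 2 of Lemma~\ref{bubble} reads
$$\int_\Sigma\zeta e^{2\omega}\le\int_X\bigl(e^{2\omega}|\nabla\zeta|+2\lambda e^{3\omega}\zeta\bigr).$$
Taking $\zeta=\eta_1$, and then $\zeta=\eta_1e^{-2\omega}$, we obtain
\begin{align}
\int_{\Sigma\cap B_1}e^{2\omega}&\le C(\tau^{1/3}+\lambda),\label{a1}\\
\area(\Sigma\cap B_1)&\le\int_{B_2}\bigl(4/s+2|\nabla\omega|+2\lambda e^\omega\bigr)\le C\tau^{1/2}s^2 .\label{a2}
\end{align}

\subsection{Choice of the constants}

The intrinsic ball of radius $s/4$ about $x$ in $\Sigma$ lies in $B_1$. Fix $\lambda$ and $\tau$ so small that four times the right side of (\ref{a1}) is at most $\tau_0$, and the right side of (\ref{a2}) is at most $\tau_0(s/4)^2$. Lemma~\ref{2D} then applies to each component of $\Sigma$, so $E$ is toral. This finishes the proof of Proposition~\ref{enclose}, and it fixes $a$, $\tau$, $\Lambda_0$ and $\Lambda$.\qed

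\section{The global induction}\label{global}

We prove Theorem~\ref{decomp}. Let $Y$ be the closure of $N_{2a\eps_0}(W)$. Put $\eps_k=2^{-k}\eps_0$ and write $\mu_k$ for $\mu_{\eps_k}$. For $x\in Y$ let $k(x)$ be the least $k\ge0$ with $\eps_k\le2\rho(x)/\Lambda_0$. For $k\le k(x)$ we have $\eps_k>\rho(x)/\Lambda_0$, so that
\begin{equation}\label{start}
\mu_k(B(x,\rho(x)))<v_0\qquad(k\le k(x)).
\end{equation}
We call $x$ \emph{active} at stage $k$ if $k\ge k(x)$, and in that case we put
$$r_k(x)=\tfrac12\rho(x)+\tfrac14\Lambda_0\eps_k\in\bigl(\tfrac12\rho(x),\,\rho(x)\bigr].$$

Starting from $W_0=W$, we construct toral domains $W_k$ such that the sets $S_k=N_{2a\eps_k}(W_k)$ lie in $Y$ and satisfy
\begin{equation}\label{ind}
\mu_k\bigl(S_k\cap B(x,r_k(x))\bigr)<2^{k(x)-k}v_0\quad\text{for every $x$ active at stage }k .
\end{equation}
When $k=k(x)$ this inequality follows from (\ref{start}). In particular (\ref{ind}) holds at stage $0$. Assume now that $W_k$ has been constructed.

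\begin{claim}\label{can}
Part 2 of Proposition~\ref{enclose} applies, with $\eps=\eps_k$ and $S=S_k$, to every compact subset of $W_k$.
\end{claim}

\begin{proof}
Let $x\in S_k$. If $x$ is not active, take $s=\rho(x)$. Then $\mu_k(B(x,s))<1$ by (\ref{start}), and $\vol B(x,s)\le(s/\Lambda_0)^3\le\tau s^3$ by the hypothesis of the theorem. If $x$ is active, take $s=\rho(x)/2$. Then $\mu_k(S_k\cap B(x,s))<1$ by (\ref{ind}). Hence this set has volume at most $\eps_k^3\le(4s/\Lambda_0)^3\le\tau s^3$.
\end{proof}

\subsection{Choosing the cells}

The next step is a thickened version of Papasoglu's argument \cite{Pap}. Put $b=4a\eps_k$. A \emph{system} is a finite, possibly empty, family $\mathcal U$ of disjoint open sets, each contained in $B(x,r_k(x))$ for some active $x$. Its \emph{core} is
$$C(\mathcal U)=\{y: B(y,b)\subset U\text{ for some }U\in\mathcal U\}.$$
Choose $\mathcal U$ so that $\mu_k(S_k\cap C(\mathcal U))$ is within $\delta=2^{-k}v_0/64$ of its supremum over all systems. Put $A=S_k\setminus C(\mathcal U)$.

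\begin{claim}\label{gain}
If $x$ is active at stage $k$, then $\mu_k(A\cap B(x,r_{k+1}(x)))<\frac1{16}2^{k(x)-k}v_0$.
\end{claim}

\begin{proof}
Let $b<t\le r_k(x)$. Remove the closed ball of radius $t$ about $x$ from each member of $\mathcal U$, and add $B(x,t)$ as a new member. This gives a system. Its core contains $B(x,t-b)$, and also every point of $C(\mathcal U)$ at distance at least $t+b$ from $x$. By the choice of $\mathcal U$,
$$\mu_k(A\cap B(x,t-b))\le\mu_k\bigl(S_k\cap\{t-b\le d(x,\cdot)<t+b\}\bigr)+\delta .$$
Now $r_k(x)-r_{k+1}(x)=\Lambda_0\eps_k/8\ge64b$. So there are $32$ disjoint shells of width $2b$ between these two radii. By (\ref{ind}), one of them meets $S_k$ in a set of measure less than $\frac1{32}2^{k(x)-k}v_0$. Take $t$ to be its middle radius.
\end{proof}

\subsection{Removing the cells}

For $U\in\mathcal U$ consider the compact set
$$K_U=\{y\in W_k: B(y,2a\eps_k)\subset U\}.$$
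By Claim~\ref{can} there is a toral domain $G_U\subset N_{a\eps_k}(K_U)$ with $K_U\subset\inte G_U$. Since $a\ge3$, we have $N_{3\eps_k}(G_U)\subset U\cap S_k$. By (\ref{ind}) this set has $\mu_k$-measure less than $v_0$, so $G_U$ is trivial by (\ref{triv}). The $G_U$ are disjoint. Their union $G_k$ is therefore a trivial toral domain.

Let $K=W_k\setminus\inte G_k$. Using Claim~\ref{can} again, choose a toral domain $W_{k+1}\subset N_{a\eps_k}(K)$ with $K\subset\inte W_{k+1}$. Then
\begin{equation}\label{chain}
W_k\subset\inte G_k\cup\inte W_{k+1}.
\end{equation}
Moreover $S_{k+1}=N_{a\eps_k}(W_{k+1})\subset N_{2a\eps_k}(K)\subset S_k$. A point $y\in K$ lies in no $K_U$, so $B(y,2a\eps_k)$ is contained in no $U\in\mathcal U$. Each $z\in S_{k+1}$ is within $2a\eps_k$ of such a point, so $B(z,b)$ is contained in no $U$. That is, $S_{k+1}\subset A$. Since $\mu_{k+1}\le8\mu_k$, Claim~\ref{gain} gives (\ref{ind}) at stage $k+1$ for the points that were already active. For the newly active points it follows from (\ref{start}). This completes the inductive step.

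\subsection{End of the proof}

Cover the compact set $Y$ by finitely many balls $B(x_i,\rho(x_i)/2)$. For large $k$ all the $x_i$ are active, and (\ref{ind}) gives
$$\mu_k(S_k)\le2^{-k}v_0\sum_i2^{k(x_i)} .$$
So $\mu_n(S_n)<v_0$ for some $n$. Since $N_{3\eps_n}(W_n)\subset S_n$, the domain $W_n$ is trivial by (\ref{triv}). Together with (\ref{chain}) this shows that $W$ is removable. Theorem~\ref{decomp} is proved, and with it Theorems~\ref{A} and~\ref{B} and Corollary~\ref{C}.\qed

\end{document}
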